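\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{warning}[thm]{Warning}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\QZ}{\mathbb{Q}/\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\cl}{cl}

\title{Dense Torsion and Noether's Problem for Simple Groups}
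\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Noether's problem over the complex numbers has a negative answer for infinitely many finite simple groups. For example, the field of invariants of $PSL_n(\FF_4)$ is not stably rational, or even retract rational, for any $n\geq 3$. The obstruction is a torsion cycle of codimension two on a smooth model of the quotient, which does not come from torsion on any divisor. We detect it by comparing the smooth model with the quotient stack in K-theory. The outcome is a criterion in finite group theory which complements the Bogomolov multiplier. It also settles the five groups of order $64$ for which Noether's problem was open.
\end{abstract}

\maketitle

\section{Introduction}

This paper gives an obstruction to the rationality of the quotient of a vector space by a finite group, and uses it to show that Noether's problem can fail for simple groups. The obstruction lives in what we call the \emph{dense torsion} of a smooth projective variety. It can be nonzero when the unramified Brauer group vanishes, and for linear quotients it can be detected by a short computation with centralisers.

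We begin by recalling what is known about Noether's problem. Next we state our results. We close the introduction by explaining the origin of the proof, which is Hone and Williamson's method for comparing two resolutions of a singular variety.

\subsection{Motivation from Noether's problem}
Let $G$ be a finite group and $V$ a faithful complex representation. Noether's problem asks whether $V/G$ is rational. One may ask for less, namely that $V/G$ be stably rational, or just \emph{retract rational}: the identity of a dense open subset should factor through an open subset of an affine space. By the no-name lemma, these two weaker properties depend only on $G$.

Saltman \cite{Sa} found the first counterexamples over $\CC$, using the unramified Brauer group. Bogomolov \cite{Bo} identified this group with
\[
B_0(G)=\{\alpha\in H^2(G,\QZ) : \alpha \text{ vanishes on every abelian subgroup}\}.
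\]
Peyre \cite{Pe} later found counterexamples with $B_0(G)=0$, using unramified cohomology of degree three. These examples are $p$-groups.

For simple groups, the evidence has pointed in the other direction. Bogomolov, Maciel and Petrov \cite{BMP} proved that $B_0(G)=0$ in type $A$, and Kunyavski\u{\i} \cite{Ku} proved it for all finite simple groups. The higher unramified cohomology is conjectured to vanish as well \cite{BPT}. Maeda \cite{Ma} solved Noether's problem positively for $A_5$, Scavia \cite{Sc1} proved stable rationality for $A_6$ and $A_7$, and the recent preprint \cite{Alt} gives a positive answer for alternating groups. The following is the problem that concerns us.

\begin{question}\label{q:simple}
Is $V/G$ stably rational for every finite simple group $G$?
\end{question}

\subsection{Main results}
The answer to Question \ref{q:simple} is no. Write $\{BG\}$ for the class of the classifying stack in the Grothendieck ring of complex stacks \cite{E1}. Our convention for unitary groups is that $SU_n(4)\subset SL_n(\FF_{16})$.

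\begin{thm}[see Theorem \ref{thm:simple}]\label{thm:simple-intro}
Let $G$ be one of the simple groups
\[
PSL_n(\FF_4)\ \ (n\geq 3),\qquad PSU_n(4)\ \ (n\geq 3),\qquad PSp_{2n}(\FF_9)\ \ (n\geq 2).
\]
Then $V/G$ is not retract rational, and hence not stably rational, for any faithful complex representation $V$. Moreover $\{BG\}\neq 1$.
\end{thm}

To our knowledge, no finite simple group was previously known to have any of these properties.

\begin{cor}
These groups have no generic polynomial over any field of characteristic zero.
\end{cor}

Indeed, a generic polynomial over $k$ makes the quotient of the regular representation retract rational over $k$ \cite[Chapter 5]{JLY}. The retraction is defined over a finitely generated subfield, and this subfield embeds in $\CC$.

Theorem \ref{thm:simple-intro} comes from a criterion which makes sense for every finite group. A \textbf{pairing} on $G$ is a function $\phi(g,h)\in\QZ$, defined on commuting pairs of elements, such that:
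\begin{enumerate}
\item[(P1)] $\phi$ is invariant under simultaneous conjugation;
\item[(P2)] $\phi(g,-)$ is a homomorphism on the centraliser $C_G(g)$;
\item[(P3)] $\phi(g,g)=0$ and $\phi(h,g)=-\phi(g,h)$.
\end{enumerate}
Pairings form an abelian group $\Alt(G)$, contravariant in $G$. A class $\alpha\in H^2(G,\QZ)$ defines a central extension of $G$, and taking commutators of lifts gives its \textbf{commutator pairing} $\phi_\alpha$. We obtain a natural map
\begin{equation}\label{eq:comm}
H^2(G,\QZ)\longrightarrow \Alt(G)
\end{equation}
with kernel $B_0(G)$. So Bogomolov's theorem says that retract rationality forces \eqref{eq:comm} to be injective. We prove that it forces surjectivity too.

\begin{thm}[see Corollary \ref{cor:main}]\label{thm:crit-intro}
If $V/G$ is retract rational, or if $\{BG\}=1$, then every pairing on $G$ is a commutator pairing.
\end{thm}

Chu, Hu, Kang and Kunyavski\u{\i} \cite{CHKK} solved Noether's problem for all but five groups of order $64$. These five have $B_0(G)=0$, and Theorem \ref{thm:crit-intro} applies to all of them.

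\begin{thm}[see Corollary \ref{cor:64}]
Let $G$ have order $64$, and let $V$ be its regular representation. If \eqref{eq:comm} is bijective then $V/G$ is rational. Otherwise $V/G$ is not retract rational.
\end{thm}

\begin{remark}
Ekedahl \cite{E2} showed that $\{BG\}\neq1$ when $B_0(G)\neq0$, and Scavia \cite{Sc2} obtained further examples from unramified cohomology of degree three.
\end{remark}

\begin{warning}
We do not produce unramified cohomology classes. In particular, Theorem \ref{thm:simple-intro} does not decide the conjecture of \cite{BPT}.
\end{warning}

\subsection{Motivation from geometric extensions}
Given two resolutions of a variety, the closure of the graph of the birational map between them gives comparison maps in both directions. These are mutually inverse over a dense open set. Hone and Williamson \cite{HW} deduce from this, and the Krull-Schmidt theorem, that the two direct images of the constant sheaf share a summand with dense support, the geometric extension.\footnote{For ordinary coefficients this was also found by McNamara \cite{Mc}.} The other summands are supported on the boundary. They stress that the argument works with coefficients in K-theory, and ask whether it lifts to coherent sheaves.

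We run this comparison with coherent sheaves, and we allow one of the two ``resolutions'' to be a quotient stack. The Grothendieck group of that stack is free. It follows that all torsion in the Grothendieck group of a smooth model of $V/G$ comes from its boundary. On a retract rational variety this controls the torsion in $\CH^2$. On the other hand, a pairing which is not a commutator pairing produces torsion in $\CH^2$ that escapes this control.

\begin{remark}
Several other ingredients have a history. Dense torsion is a version, with $\QZ$ coefficients, of the difference between coniveau and strong coniveau in degree three, studied by Benoist and Ottem \cite{BO}. Building torsion classes out of ramification data goes back to Artin and Mumford \cite{AM}. Over non-closed fields, torsion in $\CH^2$ in the presence of a free $K_0$ is familiar from Severi-Brauer varieties \cite{Ka}. Conditions like (P1)--(P3) occur in Vafa's work on discrete torsion \cite{Va}.
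\end{remark}

\section{Dense torsion}\label{sec:dense}

Here we define our invariant and relate it to K-theory. Varieties are irreducible and defined over $\CC$. In this section $X$ is any smooth projective variety, of dimension $d$.

\begin{defi}
A \textbf{test map} is a morphism $f:Y\to X$, with $Y$ smooth and projective of dimension $d-1$. A class in $\CH^2(X)$ is \textbf{divisorial} if it is a sum of classes $f_*\ell$, where $f$ is a test map and $\ell\in\Pic(Y)$ is torsion. The \textbf{dense torsion} of $X$ is
\[
T(X):=\CH^2(X)_{\mathrm{tors}}\,/\,\{\text{divisorial classes}\}.
\]
\end{defi}

Recall that a decomposition of the diagonal with multiplicity $N>0$ is an equality
\[
N[\Delta]=N[\{x\}\times X]+Z\qquad\text{in }\CH_d(X\times X),
\]
where no component of $Z$ dominates the second factor. One exists if $X$ is unirational \cite{BS}, and one may take $N=1$ if $X$ is retract rational (see \cite[\S 7]{Sch}).

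\begin{lem}\label{lem:diag}
If $X$ has a decomposition of the diagonal with multiplicity $N$, then $N\cdot T(X)=0$. In particular, $T(X)=0$ if $X$ is retract rational.
\end{lem}

\begin{proof}
Let $\xi\in\CH^2(X)$ be torsion, and let correspondences act from the first factor to the second. The cycle $\{x\}\times X$ kills $\xi$, so $N\xi=Z_*\xi$. Let $Z_j$ be a component of $Z$. Its image in the second factor has codimension $c\geq1$; let $f:Y\to X$ be a resolution of this image. The strict transform $\tilde Z_j\subset X\times Y$ maps birationally onto $Z_j$, so
\[
(Z_j)_*\xi=f_*\big((\tilde Z_j)_*\xi\big).
\]
Now $(\tilde Z_j)_*\xi$ is a torsion element of $\CH^{2-c}(Y)$. It vanishes if $c\geq2$, and its pushforward is divisorial if $c=1$.
\end{proof}

A torsion cycle need not lift to a torsion element of the Grothendieck group $K_0(X)$. A divisorial one always does.

\begin{lem}\label{lem:c2}\leavevmode
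\begin{enumerate}
\item Let $f_j:Y_j\to X$ be test maps and let $u_j\in K_0(Y_j)$ have rank zero. Then $c_2(\sum f_{j*}u_j)=-\sum f_{j*}c_1(u_j)$.
\item Every divisorial class equals $-c_2(t)$ for a torsion element $t\in K_0(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F^\bullet$ be the filtration by codimension of support. Sending a subvariety to its structure sheaf defines surjections $\CH^k\to F^k/F^{k+1}$, compatible with proper pushforward. For $k=1$ the inverse is $c_1$. The class $c_2$ is additive on $F^2$ and kills $F^3$, and for $k=2$ the inverse is $-c_2$ \cite[Examples 15.1.5 and 15.3.6]{Fu}. Since $u_j\in F^1K_0(Y_j)$, this proves (1).

For (2), let $L$ be a line bundle with $L^{\otimes m}$ trivial, and put $u=[L]-1$. Then $u$ is nilpotent, and
\[
0=(1+u)^m-1=u\left(m+\tbinom m2u+\cdots\right).
\]
The second factor is a unit after tensoring with $\QQ$, so $u$ is torsion. As $c_1(u)=c_1(L)$, the claim follows from (1).
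\end{proof}

\section{The quotient stack as a resolution}\label{sec:stack}

We now show that, on a smooth model of $V/G$, the boundary divisors are the only test maps that matter.

\subsection{The two models}\label{sec:setup}
The following notation stays fixed for the rest of the paper. Let $V^\circ\subset V$ be the locus where $G$ acts freely. Replacing $V$ by $V\oplus V$, we assume that its complement has codimension at least two. Let $d=\dim V$, and let
\[
\pi:V^\circ\longrightarrow U:=V^\circ/G
\]
be the quotient map. Choose a smooth projective variety $X\supset U$ whose boundary $D=X\setminus U$ is a simple normal crossing divisor, with components $\iota_i:D_i\to X$.

Put $P=\mathbb{P}(V\oplus\CC)$. The stack $[P/G]$ is a second smooth compactification of $U$. Its Grothendieck group $K_0^G(P)$ is free over the representation ring of $G$, by the projective bundle theorem. In particular it has no torsion.

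\subsection{Why K-theory?}
To compare $X$ with $[P/G]$ we must push forward from a stack to a variety. For Chow groups this involves dividing by the orders of stabilisers, which destroys the torsion that we hope to find. For coherent sheaves it only involves taking invariants, an exact functor. So the comparison of \cite{HW} is available integrally in K-theory, and Lemma \ref{lem:c2} will carry it back to cycles.

\subsection{The comparison}

\begin{prop}\label{prop:compare}
Every torsion element of $K_0(X)$ has the form $\sum_i\iota_{i*}t_i$, with $t_i\in K_0(D_i)$ torsion.
\end{prop}

\begin{proof}
Let $G$ act trivially on $X$, and let $\Gamma\subset X\times P$ be the closure of the graph $\{(\pi(v),v):v\in V^\circ\}$. It is $G$-stable. The graph is closed in $X\times V^\circ$ because $X$ is separated, and it is closed in $U\times P$ because $\pi$ is finite. So $\Gamma$ meets each of these open sets exactly in the graph. Define
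\begin{align*}
\Phi&:K_0(X)\to K_0^G(P), & \Phi(x)&=\mathrm{pr}_{P*}([\OO_\Gamma]\cdot \mathrm{pr}_X^*x),\\
\Psi&:K_0^G(P)\to K_0(X), & \Psi(y)&=\big(\mathrm{pr}_{X*}([\OO_\Gamma]\cdot \mathrm{pr}_P^*y)\big)^G.
\end{align*}
By flat base change and the projection formula, $\Psi\Phi$ is given by the kernel
\[
\kappa=\big(\mathrm{pr}_{13*}(\mathrm{pr}_{12}^*[\OO_\Gamma]\cdot\mathrm{pr}_{32}^*[\OO_\Gamma])\big)^G\in K_0(X\times X),
\]
where the projections are those of $X\times P\times X$.

We compute $\kappa$ over $X\times U$. On $X\times P\times U$, the class $\mathrm{pr}_{32}^*[\OO_\Gamma]$ is the structure sheaf of $X\times V^\circ$, embedded by $(x,v)\mapsto(x,v,\pi(v))$. Hence
\[
\kappa|_{X\times U}=\big((1\times\pi)_*[\OO_\Gamma|_{X\times V^\circ}]\big)^G .
\]
This is the sheaf $(\pi_*\OO_{V^\circ})^G=\OO_U$, placed on the diagonal.

Thus $[\OO_\Delta]-\kappa$ vanishes on $X\times U$. By the localisation sequence it is a combination of structure sheaves of subvarieties of $X\times D$, each of which lies in some $X\times D_i$. So there are $\kappa_i\in K_0(X\times D_i)$ with
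\[
[\OO_\Delta]=\kappa+\sum_i(1\times\iota_i)_*\kappa_i .
\]
Each $\kappa_i$ defines a homomorphism $\Theta_i:K_0(X)\to K_0(D_i)$, and we have shown that
\[
t=\Psi\Phi(t)+\sum_i\iota_{i*}\Theta_i(t)\qquad\text{for all }t\in K_0(X).
\]
If $t$ is torsion then so is $\Theta_i(t)$, while $\Phi(t)=0$ since $K_0^G(P)$ is torsion-free.
\end{proof}

\begin{cor}\label{cor:boundary}
Every divisorial class in $\CH^2(X)$ has the form $\sum_i\iota_{i*}\ell_i$, with $\ell_i\in\Pic(D_i)$ torsion.
\end{cor}

\begin{proof}
Write the class as $-c_2(t)$ with $t$ torsion, by Lemma \ref{lem:c2}(2), and write $t=\sum\iota_{i*}t_i$ as above. The $t_i$ are torsion, so they have rank zero. By Lemma \ref{lem:c2}(1) we may take $\ell_i=c_1(t_i)$.
\end{proof}

\section{Pairings and ramification}\label{sec:pairings}

The aim of this section is to attach a dense torsion class to each pairing. A pairing tells us what the residues of a Brauer class along $D$ ought to be. The torsion class is the obstruction to finding a Brauer class with those residues.

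\subsection{Ramification data}
We identify $\QZ$ with the roots of unity by the exponential. For any field $F\supset\CC$, Kummer theory then identifies $F^\times\otimes\QZ$ with the group of continuous characters $\Gal(F)\to\QZ$ of the absolute Galois group. Consider the divisor map
\[
\divi:\bigoplus_{Y}\CC(Y)^\times\longrightarrow Z^2(X),
\]
where $Y$ runs over the prime divisors of $X$. Its cokernel is $\CH^2(X)$.

\begin{defi}
A \textbf{ramification datum} is an element $\beta\in\bigoplus_Y\CC(Y)^\times\otimes\QZ$ with $\divi\beta=0$ in $Z^2(X)\otimes\QZ$. If $\tilde\beta$ is a lift to $\bigoplus_Y\CC(Y)^\times\otimes\QQ$, then $\divi\tilde\beta$ is an integral cycle. We write $\cl(\beta)\in\CH^2(X)$ for its class.
\end{defi}

Two lifts differ by an element of $\bigoplus\CC(Y)^\times$, so $\cl(\beta)$ is well defined. It is torsion, because a multiple of $\tilde\beta$ is integral.

\begin{ex}\label{ex:unram}
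Let $\ell$ be a divisor on $D_i$ with $m\ell=\divi h$. Then $h\otimes\frac1m$ is a ramification datum supported on the single divisor $D_i$, and its class is $\iota_{i*}\ell$.
\end{ex}

The residues of a class $\alpha\in\Br\CC(X)$ form a ramification datum $\partial\alpha$. The next lemma is standard, and we recall its proof in the appendix.

\begin{lem}\label{lem:brauer}
A ramification datum $\beta$ satisfies $\cl(\beta)=0$ if and only if $\beta=\partial\alpha$ for some $\alpha\in\Br\CC(X)$.
\end{lem}

\subsection{Local monodromy}
Let $K_i$ be the completion of $\CC(X)$ along $D_i$. The inertia subgroup of $\Gal(K_i)$ is central, with quotient $\Gal(\CC(D_i))$. It has a canonical topological generator $\gamma_i$, which multiplies the $m$th roots of a uniformiser by $e^{2\pi\sqrt{-1}/m}$. The $G$-torsor $\pi$ gives a homomorphism $\rho_i:\Gal(K_i)\to G$, well defined up to conjugacy. Given a pairing $\phi$, put
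\[
\beta_i^\phi(\sigma):=\phi(\rho_i(\gamma_i),\rho_i(\sigma)),\qquad\sigma\in\Gal(K_i).
\]
This is well defined by (P1), is a character by (P2), and kills inertia by (P3). So $\beta^\phi_i\in\CC(D_i)^\times\otimes\QZ$. Let $\beta^\phi=\sum_i\beta^\phi_i$.

Now let $x\in X$ be a closed point, and let $t_i$, for $i\in I(x)$, be local equations of the components of $D$ through $x$. By Abhyankar's lemma, the fundamental group of the complement of $D$ in $\operatorname{Spec}\OO^h_{X,x}$ is $\hat\ZZ^{I(x)}$, with coordinates the Kummer characters $k_i$ of the $t_i$. On this group the monodromy of $\pi$ is
\begin{equation}\label{eq:mono}
\sigma\longmapsto\prod_{i\in I(x)}g_i^{k_i(\sigma)}
\end{equation}
for some commuting elements $g_i\in G$. Let $A_x$ be the abelian group that they generate.

\begin{lem}\label{lem:local}
Let $\phi$ be a pairing.
\begin{enumerate}
\item $\beta^\phi$ is a ramification datum.
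\item If $\divi\beta_i^\phi=0$ for each $i$ separately, then $\phi=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $i\in I(x)$. By \eqref{eq:mono} and (P2), the restriction of $\beta^\phi_i$ to the fraction field of $\OO^h_{D_i,x}$ is $\sum_{j\neq i}t_j\otimes\phi(g_i,g_j)$. Hence, near $x$,
\begin{equation}\label{eq:div}
\divi\beta_i^\phi=\sum_{j\in I(x)\setminus\{i\}}[D_i\cap D_j]\otimes\phi(g_i,g_j).
\end{equation}
The sum over $i$ vanishes by (P3), which proves (1).

Under the hypothesis of (2), formula \eqref{eq:div} gives $\phi(g_i,g_j)=0$ for all $i,j\in I(x)$. A pairing is bi-additive on any abelian subgroup, so $\phi$ vanishes on every $A_x$. It remains to show that every commuting pair $(g,h)$ is conjugate into some $A_x$.

Let $F=\CC((s))((t))$, so that $\Gal(F)=\hat\ZZ^2$. The pair $(g,h)$ defines a $G$-torsor over $F$. The twist of $V$ by this torsor is a vector space by Hilbert's Theorem 90, so the twist of $V^\circ$ has an $F$-point. In other words, our torsor is the fibre of $\pi$ over some $u\in U(F)$. The ring $\OO_F=\CC[[s]]+t\,\CC((s))[[t]]$ is a henselian valuation ring with fraction field $F$ and residue field $\CC$. Since $X$ is proper, $u$ extends to $\operatorname{Spec}\OO_F$. This gives a local homomorphism $\OO_{X,x}\to\OO_F$ for a closed point $x$, which extends to $\OO^h_{X,x}$. So the monodromy $\Gal(F)\to G$ factors through \eqref{eq:mono}, up to conjugacy, as required.
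\end{proof}

For commutator pairings, $\beta^\phi$ really is a family of residues. This is the computation behind Bogomolov's formula, and it too is recalled in the appendix.

\begin{lem}\label{lem:residue}
The torsor $\pi$ induces an isomorphism $H^2(G,\QZ)\cong\Br U$, and $\partial\alpha=\beta^{\phi_\alpha}$ for all $\alpha$ in this group.
\end{lem}

\subsection{The obstruction}
All the pieces are now in place.

\begin{thm}\label{thm:main}
The following sequence is exact:
\[
H^2(G,\QZ)\longrightarrow\Alt(G)\xrightarrow{\ \phi\,\mapsto\,\cl(\beta^\phi)\ }T(X).
\]
\end{thm}

\begin{proof}
The composite is zero by Lemmas \ref{lem:brauer} and \ref{lem:residue}. Conversely, suppose that $\cl(\beta^\phi)$ is divisorial. By Corollary \ref{cor:boundary} it equals $\sum\iota_{i*}\ell_i$, with $\ell_i\in\Pic(D_i)$ torsion. Example \ref{ex:unram} gives elements $\eta_i\in\CC(D_i)^\times\otimes\QZ$ with $\divi\eta_i=0$ and $\cl(\eta_i)=\iota_{i*}\ell_i$. By Lemma \ref{lem:brauer}, there is $\alpha\in\Br\CC(X)$ with
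\[
\partial\alpha=\beta^\phi-\sum_i\eta_i .
\]
This class has no residues on $U$, so it lies in $\Br U$ by purity. By Lemma \ref{lem:residue} it comes from $H^2(G,\QZ)$, and the pairing $\psi=\phi-\phi_\alpha$ satisfies $\beta_i^\psi=\eta_i$ for all $i$. Lemma \ref{lem:local}(2) now gives $\psi=0$.
\end{proof}

\section{The Krull-Schmidt theorem and the class of $BG$}

Theorem \ref{thm:main} and Lemma \ref{lem:diag} already obstruct retract rationality. To obstruct the equality $\{BG\}=1$, we need to turn an identity in a Grothendieck ring into actual maps. As in \cite[\S4]{HW}, we complete at a prime and compare indecomposable summands.

\begin{prop}\label{prop:class}
If $\{BG\}=1$, then $T(X)=0$.
\end{prop}

\begin{proof}
The Grothendieck ring of stacks is obtained from $K_0(\mathrm{Var})$ by inverting $\LL$ and the $\LL^k-1$, and classes are multiplicative in torsors under general linear groups \cite{E1}. Let $H=GL(V)$ and $e=\dim H$. The variety $(H\times V)/G$ is a vector bundle over $H/G$, so its class is $\LL^d\{H\}\{BG\}=\LL^d\{H\}$. It has a dense open subset which is an $H$-torsor over $U$. Since $\{H\}$ is a monic polynomial of degree $e$ in $\LL$, we get a relation
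\begin{equation}\label{eq:rel}
\LL^e(\{X\}-\LL^d)=\sum_j n_j\{Y_j\},
\end{equation}
with $n_j\in\ZZ$, and $Y_j$ smooth and projective of dimension less than $e+d$.

Fix a prime $p$. For $Y$ smooth projective and $i\in\ZZ$, let $(Y,i)$ denote the graded module $H_{*-2i}(Y,\ZZ_p)$. A morphism $(Y,i)\to(Y',i')$ is a $\ZZ_p$-linear combination of the maps induced by subvarieties of $Y\times Y'$ of dimension $\dim Y+i-i'$. Adjoining finite sums and summands gives an additive category $\mathcal M$. Its morphism groups are finitely generated over $\ZZ_p$ and its idempotents split, so it is Krull-Schmidt. The twist $i\mapsto i+1$ permutes the isomorphism classes of indecomposables freely, as these are nonzero bounded graded modules. The split Grothendieck group of $\mathcal M$ is therefore a free $\ZZ[\LL^{\pm1}]$-module.

By the blow-up formula and Bittner's presentation \cite{Bi}, the rule $Y\mapsto(Y,0)$ defines a $\ZZ[\LL]$-linear map from $K_0(\mathrm{Var})$ to this module. The module embeds in its localisations, so \eqref{eq:rel} holds there. By the Krull-Schmidt theorem, $(X,0)$ is then a summand of a finite sum of copies of $(\mathrm{pt},d)$ and the $(Y_j,-e)$.

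Now look in degree $2d-4$. There $(X,0)$ is $H^4(X,\ZZ_p)$, the object $(\mathrm{pt},d)$ is zero, and $(Y_j,-e)$ is $H^{4-2c}(Y_j,\ZZ_p)$, where $c=e+d-\dim Y_j\geq1$. The last group can have torsion only if $c=1$. In that case the morphisms $(Y_j,-e)\to(X,0)$ come from subvarieties of dimension $d-1$, and their resolutions give test maps. Letting $p$ vary, we find that the torsion of $H^4(X,\ZZ)$ is spanned by pushforwards of torsion classes in $H^2$ along test maps. Every torsion class in $H^2$ is the Chern class of a torsion line bundle. So $T(X)$ is generated by homologically trivial torsion cycles.

As $X$ is unirational, homologically trivial cycles of codimension two are algebraically trivial \cite[Theorem 1]{BS}. The group of algebraically trivial classes is divisible, and hence so is its torsion subgroup. Thus $T(X)$ is divisible. It has finite exponent by Lemma \ref{lem:diag}, so it is zero.
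\end{proof}

Combining this with Lemma \ref{lem:diag} and Theorem \ref{thm:main}, we obtain our criterion.

\begin{cor}\label{cor:main}
Suppose that $G$ has a pairing which is not a commutator pairing. Then $V/G$ is not retract rational, and $\{BG\}\neq1$.
\end{cor}

\section{Applications}

What remains is finite group theory. All of our pairings are obtained by extending an alternating form on an abelian subgroup by zero.

\begin{lem}\label{lem:extend}
Let $C\subset G$ be an abelian subgroup, and $\omega:C\times C\to\QZ$ an alternating bi-additive form. Let $C^\circ$ be the complement of its radical. Suppose that:
\begin{enumerate}
\item $C_G(u)=C$ for all $u\in C^\circ$;
\item the normaliser of $C$ preserves $\omega$.
\end{enumerate}
Then $\omega$ extends to a pairing $\phi$ on $G$, such that $\phi(g,-)=0$ unless $g$ is conjugate to an element of $C^\circ$.
\end{lem}

\begin{proof}
By (2), each conjugate $C'$ of $C$ carries a well defined form $\omega'$. Put $\phi(g,h)=\omega'(g,h)$ if $g$ and $h$ lie in a common conjugate $C'$, and $\phi(g,h)=0$ otherwise. An element of two distinct conjugates is centralised by both, so by (1) it lies in the radical of both. Hence $\phi$ is well defined, and (P1) and (P3) are clear. If $g\in C'^\circ$, then $C_G(g)=C'$ and $\phi(g,-)=\omega'(g,-)$. For all other $g$ we have $\phi(g,-)=0$. This gives (P2).
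\end{proof}

We start with the group $UT_3(\FF_q)$ of upper unitriangular matrices, where $q=p^r$. Say that $G$ has \textbf{Heisenberg type} $q$ if there is an isomorphism $G/Z(G)\cong\FF_q^2$ under which two elements of $G$ commute exactly when their images lie on a common $\FF_q$-line. This holds for $UT_3(\FF_q)$, and for every group isoclinic to it.

\begin{lem}\label{lem:inflate}
Let $G$ have Heisenberg type $q$, and let $\phi$ be a commutator pairing with $\phi(z,-)=0$ for all $z\in Z(G)$.
\begin{enumerate}
\item $\phi$ is induced by an alternating bi-additive form $b$ on $\FF_q^2$.
\item If $q=4$, then $b$ is nonzero on an even number of the five lines.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tilde G$ be a central extension by $\QZ$ which gives $\phi$. The preimage $\tilde Z$ of $Z(G)$ is central in $\tilde G$ by hypothesis. So the commutator is an alternating bi-additive map $\FF_q^2\times\FF_q^2\to\tilde Z$. Since $\QZ$ is divisible there is a retraction $\tilde Z\to\QZ$, and composing with it gives $b$.

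For (2), choose $\zeta\in\FF_4\setminus\FF_2$. For $v\neq0$, we have $b(v,\zeta v)\neq0$ exactly when $b$ is nonzero on the line through $v$. The function $v\mapsto b(v,\zeta v)$ is a polynomial of degree at most two on $\FF_2^4$, so its values sum to zero. Each line has three nonzero vectors, and the claim follows.
\end{proof}

\begin{prop}\label{prop:heis}
Let $G$ have Heisenberg type $q=p^r$, with $r\geq2$. Then $G$ has a pairing which is not a commutator pairing. In particular, $V/G$ is not retract rational.
\end{prop}

\begin{proof}
Lemma \ref{lem:extend} applies to the preimage of any line, with any alternating form pulled back from that line. Summing over the lines gives an $\FF_p$-vector space of pairings of dimension $(q+1)\binom r2$, all of which vanish when one argument is central. By Lemma \ref{lem:inflate}, the commutator pairings among them come from alternating forms on $\FF_q^2$. The forms $\operatorname{Tr}_{\FF_q/\FF_p}(c\det)$, for $c\in\FF_q$, vanish on every line. So these commutator pairings form a space of dimension at most $\binom{2r}2-r=4\binom r2$. But $q+1>4$.
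\end{proof}

\begin{cor}\label{cor:64}
Let $G$ have order $64$. The quotient of its regular representation is rational if \eqref{eq:comm} is bijective, and is not retract rational otherwise.
\end{cor}

\begin{proof}
The second statement follows from \cite{Bo} and Corollary \ref{cor:main}. By \cite{CHKK}, the quotient is rational whenever $B_0(G)=0$, except possibly for the groups numbered $241$ to $245$ in the small groups library. These form one isoclinism family (see also \cite{Ho}), and number $242$ is $UT_3(\FF_4)$. By Proposition \ref{prop:heis}, the map \eqref{eq:comm} is not surjective for any of them.
\end{proof}

\begin{warning}
Irrationality does not pass from a subgroup to the whole group, since every finite group embeds in a symmetric group. For simple groups we therefore need a pairing which is defined globally. Regular unipotent elements provide one.
\end{warning}

\begin{thm}\label{thm:simple}
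Let $G$ be $PSL_n(\FF_4)$ or $PSU_n(4)$ with $n\geq3$, or $PSp_{2n}(\FF_9)$ with $n\geq2$. Then $V/G$ is not retract rational, and $\{BG\}\neq1$. The same holds for $GL_n(\FF_4)$, $SL_n(\FF_4)$ and $PGL_n(\FF_4)$, for $n\geq3$.
\end{thm}

\begin{proof}
Let $H$ be $GL_n(\FF_4)$, $SU_n(4)$ or $Sp_{2n}(\FF_9)$, and let $S$ be $SL_n(\FF_4)$, $SU_n(4)$ or $Sp_{2n}(\FF_9)$ respectively. Let $Z$ be the group of scalars in $H$. For each $G$ in the statement, the map $S\to H/Z$ factors through $G$. By Corollary \ref{cor:main}, it suffices to find a pairing on $H/Z$ whose pullback to $S$ is not a commutator pairing.

\emph{The abelian subgroup.} Let $\FF$ be $\FF_4$, $\FF_{16}$ or $\FF_9$, and let $m$ be $n$, $n$ or $2n$. We realise the natural module of $H$ as the ring $R=\FF[\epsilon]/(\epsilon^m)$. In the unitary case let $f\mapsto\bar f$ raise the coefficients to the fourth power, and in the symplectic case let $\bar f(\epsilon)=f(-\epsilon)$. Then
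\[
\langle f,g\rangle:=\text{the coefficient of $\epsilon^{m-1}$ in }f\bar g
\]
is a nondegenerate hermitian, respectively symplectic, form. Multiplication by $u\in R$ is an isometry exactly when $u\bar u=1$.

Put $\tilde C=H\cap R^\times$ and $C=\tilde C/Z$, and consider the homomorphism
\[
a:C\to\FF,\qquad a(c_0+c_1\epsilon+\cdots)=c_1/c_0 .
\]
In the linear case, $1+c\epsilon$ lies in $S$ and maps to $c$. In the other two cases, put $f=1+c\epsilon$. Then $f/\bar f$ lies in $S$, and maps to $c+c^4$, respectively $2c$. In the unitary case $u\bar u=1$ also forces $a(u)\in\FF_4$. So the image of $a$ is $\FF_4$, $\FF_4$ or $\FF_9$, and it is already attained on $S\cap\tilde C$. In each case this image is a plane over the prime field. Let $\omega$ be the pullback to $C$ of a nonzero alternating form on this plane. Its radical is $\ker a$.

\emph{Centralisers.} Let $u\in\tilde C$ with $a(u)\neq0$. Then $u$ generates the algebra $R$, and $R$ is its own commutant. If $xux^{-1}=zu$ with $x\in H$ and $z\in Z$, then $z=1$, because $u$ has only one eigenvalue. So $x\in\tilde C$. This is condition (1) of Lemma \ref{lem:extend} for $C\subset H/Z$.

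\emph{Normalisers.} If $x\in H$ normalises $\tilde C$, then it normalises its linear span $R$. Thus $x\epsilon x^{-1}\equiv\lambda\epsilon\pmod{\epsilon^2}$ for some $\lambda\in\FF^\times$, and conjugation by $x$ multiplies $a$ by $\lambda$. In characteristic two this preserves $\omega$, since $\FF_2^2$ has only one nonzero alternating form. In the symplectic case, put $w=x^{-1}(1)\in R$. Then
\[
\lambda^{m-1}=\langle x\epsilon^{m-1}x^{-1}(1),1\rangle=\langle\epsilon^{m-1}w,w\rangle=w(0)^2 .
\]
As $m-1$ is odd, $\lambda$ is a square. So multiplication by $\lambda$ on $\FF_9$ has determinant $1$ over $\FF_3$, and it preserves $\omega$.

\emph{Conclusion.} Lemma \ref{lem:extend} gives a pairing $\phi$ on $H/Z$, and its pullback to $S$ is nonzero. The Schur multiplier of $S$ is trivial, with the single exception of $SL_3(\FF_4)$ \cite[\S6.1]{GLS}. Outside this case we are done.

For $SL_3(\FF_4)$, we restrict $\phi$ further to $UT_3(\FF_4)$. A unipotent element of $R^\times$ has a single Jordan block exactly when $a\neq0$. So $\phi(g,-)=0$ for $g\in UT_3(\FF_4)$, unless $g$ has a single Jordan block, that is, unless both of its superdiagonal entries are nonzero. In particular $\phi$ vanishes when one argument is central, and it vanishes over the two coordinate lines of $\FF_4^2$. Let $g,h$ lift an $\FF_2$-basis of one of the other three lines. After conjugating in $GL_3(\FF_4)$, we may assume that $g=1+\epsilon$, and then $h\in R$. Each of $g$, $h$ and $gh$ has a single Jordan block, so $a(g)$ and $a(h)$ form a basis of $\FF_4$, and $\phi(g,h)\neq0$. Thus $\phi$ is nonzero over exactly three lines. By Lemma \ref{lem:inflate}(2), it is not a commutator pairing.
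\end{proof}

\begin{ex}[Exceptional Schur multipliers]
The construction also gives nonzero pairings on $SL_2(\FF_4)\cong A_5$ and $PSp_2(\FF_9)\cong A_6$, of orders two and three. For these groups $V/G$ is stably rational \cite{Ma,Sc1}. So Corollary \ref{cor:main} forces $A_5$ to have a double cover and $A_6$ to have a triple cover. These are the exceptional multipliers of $SL_2$ over $\FF_4$ and $\FF_9$. In higher rank the pairing survives, but no central extension induces it.
\end{ex}

Two questions are left open by these examples.

\begin{question}
Does all unramified cohomology of positive degree vanish for $UT_3(\FF_4)$, or for $PSL_3(\FF_4)$?
\end{question}

\begin{question}
Over $\FF_{2^r}$, the regular unipotent elements carry an invariant alternating form in $r$ variables in place of two. Does it obstruct stable rationality for $PSL_n(\FF_{2^r})$ when $r,n\geq3$? One may hope to replace K-theory by a Morava K-theory in \S\ref{sec:stack}.
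\end{question}

\section{Appendix}

We collect here the proofs of the two lemmas on Brauer groups. If $F\supset\CC$, every class in $\Br F((t))$ is uniquely of the form $\alpha_0+k\cup\chi$. Here $\alpha_0\in\Br F$, $k$ is the $\hat\ZZ$-valued Kummer character of $t$, and $\chi$ is a character of $\Gal(F)$. We normalise the residue of this class to be $\chi$.

\begin{proof}[Proof of Lemma \ref{lem:brauer}]
Consider the Gersten complex
\[
K_2(\CC(X))\xrightarrow{\ \mathrm{tame}\ }\bigoplus_Y\CC(Y)^\times\xrightarrow{\ \divi\ }Z^2(X),
\]
whose middle homology is $H^1(X,\mathcal K_2)$. We use two facts. First, the Galois symbol $K_2(\CC(X))\otimes\QZ\to\Br\CC(X)$ is surjective \cite{MS}, and it carries the tame symbol to the residue, up to a universal sign. Second, as $X$ is smooth and projective over $\CC$, the group $H^1(X,\mathcal K_2)$ is an extension of a finite group by a divisible group \cite[Theorem 2.2]{CTR}. It therefore surjects onto $H^1(X,\mathcal K_2)\otimes\QQ$.

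If $\beta=\partial\alpha$, then $\beta$ has a lift $\mathrm{tame}(s)$ with $s\in K_2(\CC(X))\otimes\QQ$. This lift has zero divisor, so $\cl(\beta)=0$.

Conversely, let $\cl(\beta)=0$. After changing a lift $\tilde\beta$ by an integral element, we may assume that $\divi\tilde\beta=0$. Then $\tilde\beta$ defines a class in $H^1(X,\mathcal K_2)\otimes\QQ$. By the second fact, $\tilde\beta$ is the sum of an integral element and $\mathrm{tame}(s)$, for some $s\in K_2(\CC(X))\otimes\QQ$. The Galois symbol of $\pm s$ has residues $\beta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:residue}]
The complement of $V^\circ$ in $V$ has codimension at least two. So $\OO(V^\circ)^\times=\CC^\times$ and $\Pic V^\circ=0$, and $\Br V^\circ=\Br V=0$ by purity. The Hochschild-Serre spectral sequence now gives
\[
\Br U\cong H^2(G,\CC^\times)=H^2(G,\QZ).
\]
The image of $\alpha$ in $\Br K_i$ is $\rho_i^*\alpha$. Write it as $\alpha_0+k\cup\chi$, so that $\chi$ is the residue along $D_i$. The commutator pairing of a cocycle $c$ is $c(g,h)-c(h,g)$. We evaluate it on $(\gamma_i,\sigma)$. The class $\alpha_0$ contributes zero, being inflated from the quotient by inertia. The class $k\cup\chi$ contributes
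\[
k(\gamma_i)\chi(\sigma)-k(\sigma)\chi(\gamma_i)=\chi(\sigma).
\]
Hence $\beta_i^{\phi_\alpha}=\chi$.
\end{proof}

\end{document}
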